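\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\stmt}[1]{\medskip\noindent\textbf{#1.}\ }
\newcommand{\pf}[1]{\smallskip\noindent\emph{#1.}\ }
\newcommand{\done}{\hfill$\square$\medskip}

\title{KAM tori for slowly decaying wave packets in random discrete nonlinear Schr\"odinger models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Johansson, Kopidakis and Aubry argued that a square summable wave packet in a disordered nonlinear chain lies on an invariant torus, except with a probability proportional to its squared norm. They estimated the lowest order resonances, treating the mode frequencies as random numbers and the modes as uniformly localized. For independent frequencies and exponentially decaying couplings we prove their bound to all orders and for all times. It holds for every square summable initial condition, in any dimension, with a constant polynomial in the localization length. For the random discrete nonlinear Schr\"odinger chain itself, at strong disorder, we prove a corresponding bound with a small power of the site densities in place of the densities. This covers prescribed initial conditions of arbitrary shape with power-law tails.
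\end{abstract}

A nearly integrable Hamiltonian system with finitely many degrees of freedom moves, according to KAM theory, on an invariant torus for most initial conditions. The classical estimates deteriorate as degrees of freedom are added, and extensions to infinite systems compensate by making the amplitudes decay rapidly. For lattices with independent random frequencies and purely nonlinear coupling, Fr\"ohlich, Spencer and Wayne \cite{FSW} and P\"oschel \cite{Po} constructed infinite-dimensional tori whose amplitudes decay faster than any power. The same restriction appears in the constructions of full-dimensional tori for Schr\"odinger equations on the circle that follow Bourgain \cite{Bo}. Tong and Li \cite{TL}, who review that literature, showed that the usual Diophantine condition on individual divisors need not preserve a torus with power-law decay.

Our main example is the random discrete nonlinear Schr\"odinger (DNLS) chain
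\begin{equation}
i\dot\psi_n=(\epsilon_n+\chi|\psi_n|^2)\psi_n-C(\psi_{n+1}+\psi_{n-1}),\qquad n\in\mathbb Z,
\label{dnls}
\end{equation}
with $\chi\neq0$ and independent $\epsilon_n$ uniform in $[-W/2,W/2]$. Special solutions with finitely many frequencies were found by Bourgain and Wang \cite{BW} at strong disorder, and by Liu and Wang \cite{LW} at any disorder. For general initial conditions, localization has been proved over long finite times \cite{WZ,CSZ,MSWZ}, and likewise for power-law data in lattices without linear coupling \cite{CSZ2}.

Johansson, Kopidakis and Aubry \cite{JKA} conjectured that a \emph{given} $\ell^2$ initial condition of small norm evolves almost periodically with high probability (see also \cite{ILF}). They wrote eq.~(\ref{dnls}) in terms of the amplitudes $\mu_p$ of the Anderson modes, obtaining a real Hamiltonian of the form
\begin{equation}
H=\sum_p\omega_p|\mu_p|^2+\chi\sum_\nu V_\nu\,\mu^\nu .
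\label{modes}
\end{equation}
Here $\mu^\nu$ runs over the monomials of degree four in $\mu,\bar\mu$; we write $\diam\nu$ for the diameter of the set of sites involved. They then regarded the $\omega_p$ as random numbers with density at most $P_0$, and assumed a uniform exponential bound on the modes, with localization length $\xi$. That bound gives $|V_\nu|\le e^{-\diam\nu/\xi}$ once a constant is absorbed in $\chi$. They found that a lowest order resonance has probability $\lesssim\xi^2P_0|\chi|\mathcal N$, where $\mathcal N=\sum_p|\mu_p(0)|^2$. Higher orders, and the existence of the torus, were left as conjectures.

In this work we prove two statements of this kind, neither of which requires rapid decay. We say that an initial condition \emph{lies on a KAM torus} if its solution has, for all real $t$, the components
\begin{equation}
\sum_k c_{n,k}\,e^{-i(k\cdot\Omega)t},\qquad\text{with}\quad\sum_n\Big(\sum_k|c_{n,k}|\Big)^2<\infty .
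\label{ap}
\end{equation}
The index $k$ runs over finitely supported integer vectors on the lattice, and the real numbers $\Omega_p$ are rationally independent. Such a solution is almost periodic in $\ell^2$ and does not spread.

\stmt{Theorem 1}\emph{There are absolute constants $c_0,c$ such that, for $W\ge c_0|C|$, every nonrandom initial condition of eq.~(\ref{dnls}) lies on a KAM torus with probability at least}
\[
1-c\sum_n\big(|\chi|\,|\psi_n(0)|^2/W\big)^{1/70}.
\]
\emph{If $\psi_n(0)=O(|n|^{-\gamma})$ with $\gamma>35$, then on this event $\sup_t|\psi_n(t)|=O(|n|^{-28})$.}

\stmt{Theorem 2}\emph{Consider (\ref{modes}) on $\mathbb Z^d$, with nonrandom $|V_\nu|\le e^{-\diam\nu/\xi}$ and $\xi\ge1$. Let the $\omega_p$ be independent, with densities at most $P_0$ supported in an interval of length $W$. Every nonrandom $\mu(0)\in\ell^2$ lies on a KAM torus with probability at least}
\[
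1-c\,\xi^aP_0|\chi|\,\mathcal N ,
\]
\emph{where $c$ and $a$ depend only on $d$ and $P_0W$. On this event, with $e_p$ the unit vector at $p$,}
\begin{equation}
\sum_k|c_{p,k}-\mu_p(0)\delta_{k,e_p}|\le\frac{b_p}{\xi},\qquad
b_p^2=\sum_q\frac{|\mu_q(0)|^2}{(1+|p-q|)^{d+1}} .
\label{close}
\end{equation}

If $|\mu_p(0)|>b_p/\xi$ for all $p$, then every $\Omega_p$ occurs in the motion, and the torus has one angle per site. After increasing $\xi$, this holds for $|\mu_p(0)|^2\propto(1+|p|)^{-\gamma}$ with any $d<\gamma\le d+1$.

The linear dependence on $\mathcal N$ is optimal for the conclusion (\ref{close}). Take uniform frequencies, a single coupling proportional to $|\mu_0|^2\operatorname{Re}(\mu_0\bar\mu_1)$, and all the norm in mode $0$. With probability of order $P_0|\chi|\mathcal N$ we have $|\omega_0-\omega_1|\le|\chi|\mathcal N$. Rescaling time and amplitude then shows that $|\mu_1|$ reaches a fixed fraction of $\sqrt{\mathcal N}$, contrary to (\ref{close}) for large $\xi$.

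The argument runs as follows. The number of resonances grows exponentially with their order, so some divisors are exponentially small. Paying for the worst divisor at every KAM step would lead to a divergence. We therefore impose a joint condition on families of \emph{linearly independent} divisors, and show that it controls all the products of divisors met in the iteration. The idea of estimating independent denominators probabilistically, and treating overlapping ones separately, comes from work on many-body localization \cite{Im,DGHP}. For eq.~(\ref{dnls}) we must also show that the Anderson eigenvalues can be varied independently. We do this by relating their Jacobian to a self-adjoint operator on pairs of sites.

Both theorems follow from one statement in finite volume. Distances and connectedness in $\mathbb Z^d$ refer to the maximum norm. We put $|k|=\sum_p|k_p|$, and let $r_p(k)$ be the largest distance from $p$ to a site of $\supp k$, with $r_p(0)=0$.

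\stmt{Proposition}\emph{Given $d,\beta,\Gamma\ge1$, there is $a$ such that the following holds for $0<\sigma\le1/2$ and every finite box $\Lambda\subset\mathbb Z^d$. Let $\rho_p,\tau_p>0$ satisfy $\rho_p/\rho_q,\ \tau_p/\tau_q\le(1+|p-q|)^\beta$. Let the $\omega_p$ be independent, with density at most $\Gamma/W_p$ supported in an interval $\mathcal I_p$ of length $W_p$. Let}
\[
H=\sum_{p\in\Lambda}\omega_p|z_p|^2+\sum_\nu P_\nu(\omega)z^\nu ,
\]
\emph{with monomials in $z,\bar z$ of degree one to four, be real for real $\omega$. Suppose that the $P_\nu$ and the initial condition $z^0(\omega)$ are analytic on the complex domain $\operatorname{dist}(\omega_p,\mathcal I_p)<\tau_p$, where they satisfy}
\begin{equation}
|z_p^0|\le\tfrac14\sqrt{\rho_p},\qquad
|P_\nu|\,(\sqrt\rho)^{\nu}\le\sigma^ae^{-8\sigma\diam\nu}\max_{p\in\nu}\rho_p\tau_p .
\label{small}
\end{equation}
\emph{Then, with probability at least $1-\sum_p\tau_p/W_p$, the solution has the form (\ref{ap}), with $|\Omega_p-\omega_p|\le\tau_p$ and}
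\begin{equation}
\sum_k|c_{p,k}-z^0_p\delta_{k,e_p}|\,e^{\sigma(|k|+r_p(k))}\le\sigma\sqrt{\rho_p},\qquad
|k\cdot\Omega|\ge\gamma_k\min_{p\in\supp k}\tau_p\quad(k\ne0).
\label{concl}
\end{equation}
\emph{The numbers $\gamma_k>0$ depend only on $k,d,\Gamma$.}
\medskip

In its proof we may assume $\tau_p\le W_p$. The letter $c$ denotes constants depending only on $d,\beta,\Gamma$.

We begin with the resonances. A \emph{box of scale} $l\ge0$ is a cube $2^l(m+[0,1)^d)$ with $m\in\mathbb Z^d$. Let $N_l(S)$ be the number of these that meet a set $S$. Define
\[
g_j(k)=\sum_x|k_x|^{1/2}+\sum_{l=0}^jN_l(\supp k),\qquad
\lambda(k)=\log^+\frac{\min_{p\in\supp k}\tau_p}{|k\cdot\Omega|}\quad(k\neq0).
\]
We call $\lambda(k)$ the \emph{loss} of $k$.

A \emph{diagram} of depth $j$ is a finite set of atoms, each carrying a site in $\Lambda$ and a sign, together with partitions $\mathcal P_0,\dots,\mathcal P_j$ of the atoms. Each partition refines the next, and $\mathcal P_j$ is trivial. The blocks of $\mathcal P_l$ are the \emph{nodes} of level $l$; the same set at two levels counts as two nodes. The nodes form a rooted tree, and $v\le u$ means that $v$ is $u$ or a descendant of $u$.

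For a set $v$ of atoms, let $m_v(x)$ be the number of its atoms at $x$, and let $k_v(x)$ be the sum of their signs. A node $v$ of level $l$ has \emph{cost} $N_l(\supp m_v)$, to which we add $\sum_xm_v(x)^{1/2}$ if $l=0$. The total cost of the diagram is denoted by $G$. The node is \emph{compact} if $k_v\ne0$ and $\diam\supp m_v<2^l$. We write $g(v)=g_l(k_v)$. By subadditivity,
\begin{equation}
g(v)\le\text{total cost of the nodes}\le v .
\label{gcost}
\end{equation}

The \emph{trivial diagram} of $k$ has $|k_x|$ atoms of the sign of $k_x$ at each $x$, and only trivial partitions. Its cost is $g_j(k)$. \emph{Pruning} at a compact node $v$ means replacing the subdiagram of nodes $\le v$ by the trivial diagram of $k_v$. The other nodes keep their vectors, their costs do not increase, and compact ones stay compact.

We call $\Omega$ \emph{nonresonant} if, in every diagram with a compact root, every family $\mathcal F$ of compact nodes with linearly independent vectors satisfies
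\begin{equation}
\sum_{v\in\mathcal F}\lambda(k_v)\le BG .
\label{D}
\end{equation}
For trivial diagrams this gives
\begin{equation}
\lambda(k)\le Bg_j(k)\qquad\text{if }\diam\supp k<2^j ,
\label{D1}
\end{equation}
which implies the second inequality in (\ref{concl}). The constant $B$ is fixed by the next lemma.

\stmt{Lemma 1}\emph{Let $\Omega$ be random, with each $\Omega_p$ confined to an interval of length $2W_p$. Suppose that $(\Omega_p)_{p\in U}$ has density at most $\prod_{p\in U}2\Gamma/W_p$ for every $U\subset\Lambda$. If $B=B(d,\Gamma)$ is large, then $\Omega$ is nonresonant with probability at least $1-\sum_p\tau_p/W_p$.}

\pf{Proof} We first count families. Encode a diagram with compact root by a tree whose vertices are pairs $(v,Q)$, where $v$ is a node of level $l$ and $Q$ is a box of scale $l$ meeting $\supp m_v$. Take one such $Q$ if $v$ is compact, and all of them otherwise. Attach $(v,Q)$ to a vertex of the parent of $v$: the only one if the parent is compact, and otherwise the one whose box contains $Q$. Given the box of the parent vertex, there are at most $6^d$ possibilities for $Q$. Label each vertex $(v,x)$ of level $0$ by $k_v(x)$.

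The vector of a compact node is recovered by adding the labels below its vertex. If $G\le n$, there are at most $n$ vertices, and the square roots of the moduli of the labels sum to at most $n$. Hence there are at most $c^n$ choices of the tree, the relative positions of its boxes, the labels and a subset of vertices. If some atom lies at a given site $x$, the root box has at most $3^d$ positions. So at most $c^n$ families of vectors that involve $x$ occur in such diagrams.

Let $k_1,\dots,k_r$ be such a family, linearly independent, and let $U$ be the union of the supports. Then $r\le|U|\le n$. Choose sites $x_i\in\supp k_i$ giving a nonzero minor, which is an integer. Using the $k_i\cdot\Omega$ as integration variables in place of the $\Omega_{x_i}$, and $\int_{-\tau}^{\tau}(\tau/|y|)^{1/2}dy=4\tau$, we obtain
\[
\mathbb E\prod_ie^{\lambda(k_i)/2}\,\mathbf 1_{\lambda(k_i)>0}\le(8\Gamma)^n\,\tau_{x_1}/W_{x_1}.
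\]
In a violation of (\ref{D}), vectors with zero loss may be discarded. Take $n=\lceil G\rceil\ge2$ and apply Markov's inequality. The probability of a violation is at most
\[
\sum_x\frac{\tau_x}{W_x}\sum_{n\ge2}(8\Gamma c)^ne^{-B(n-1)/2},
\]
and the inner sum is at most $1$ for large $B$.\done

We next remove the requirement of independence. Fix $j_0$ and positive numbers $K_l=K_{j_0}(5/4)^{l-j_0}$. A compact node $v$ of level $l\ge j_0$ is \emph{marked} if $K_l\le g(v)\le8K_l$.

\stmt{Lemma 2}\emph{If $\Omega$ is nonresonant, then in every diagram the losses of all marked nodes sum to at most $530BG$.}

\pf{Proof} We divide the marked nodes into pieces, bound the total cost of the pieces, and then apply (\ref{D}) in each.

(i) Say that $v\le u$ is \emph{dominant in} $u$ if $|k_v(x)|>m_u(x)-m_v(x)$ at some site $x$. By the triangle inequality, every node between $v$ and $u$ is then dominant too. Call the maximal marked nodes \emph{tops}. The \emph{piece} of a top $u$ consists of the marked nodes dominant in $u$, and includes $u$. The maximal marked nodes below $u$ that are not in its piece are its \emph{successors}. They are declared tops in turn. The pieces so obtained partition the marked nodes, and a successor $v$ of $u$ satisfies
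\begin{equation}
|k_v(x)|\le\min\{m_v(x),\,m_u(x)-m_v(x)\}\quad\text{for all }x.
\label{succ}
\end{equation}

(ii) Nonnegative numbers $y_0,\dots,y_n$ with sum $y$ satisfy
\begin{equation}
\sum_{i\ge1}\min(y_i,y-y_i)^{1/2}\le4\Big(\sum_{i\ge0}y_i^{1/2}-y^{1/2}\Big).
\label{conc}
\end{equation}
Indeed, let $\Sigma$ be the sum of the $y_i^{1/2}$ with a largest one omitted. The left side is at most $2\Sigma$, while $y^{1/2}\le\max_iy_i^{1/2}+\Sigma/2$.

Fix a site $x$. Apply (\ref{conc}) with $y=m_u(x)$, with $y_i=m_{v_i}(x)$ for the successors $v_i$ of $u$, and with $y_0$ the remainder. On summing over tops, the right sides telescope and are bounded by four times the sum of the $y_0^{1/2}$. The remainders come from disjoint unions of nodes of level $0$. By (\ref{succ}), the sum of $|k_v(x)|^{1/2}$ over all successors is therefore at most $4\sum_{v\in\mathcal P_0}m_v(x)^{1/2}$.

Now fix a box $Q$ of scale $l$. Repeat the argument for the tops of level at least $l$, replacing $m_v(x)$ by the number of nodes of level $l$ that are $\le v$ and have an atom in $Q$. If $\supp k_{v_i}$ meets $Q$, then (\ref{succ}) gives $\min(y_i,y-y_i)\ge1$. So the number of these successors is at most four times the number of nodes of level $l$ with an atom in $Q$.

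Summing over $x$ and $Q$ gives $\sum g(v)\le4G$, the sum being over all successors. Let $G_u$ be the cost of the subdiagram at $u$, pruned at the successors of $u$. Then $\sum_uG_u\le5G$. It remains to bound the total loss in the piece of $u$ by $106BG_u$.

(iii) The piece is itself a rooted tree. Cut it into maximal \emph{chains} $v_1<\dots<v_n$ in which $v_i$ is the only child of $v_{i+1}$ in the piece. Suppose $n\ge14$. Since $(5/4)^{13}>16$, the definition of marking gives $g(v_1)\le g(v_n)/2$ and $\sum_ig(v_i)\le40g(v_n)$. Let $G'$ be the cost, in the pruned diagram, of the nodes that are $\le v_n$ but not $\le v_1$. Pruning also at $v_1$ and using (\ref{gcost}) gives $g(v_n)\le g(v_1)+G'$. By (\ref{D1}), the chain has total loss at most $80BG'$. Different chains use disjoint sets of nodes, so the long chains contribute at most $80BG_u$.

(iv) The chains form a tree in which each vertex has either no child or at least two. In the latter case single out a first and a second child. For fixed $i\le13$, let $\mathcal F$ consist of the $i$th nodes of those chains that are not first children. We claim that their vectors are independent.

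For $v\in\mathcal F$, descend from its chain through first children to a minimal node $b$ of the piece. Then $b$ is disjoint from every member of $\mathcal F$ below $v$. Let $v^*$ be the set of atoms of $v$ with those members removed. The sets $v^*$ are disjoint, and $b\subset v^*$. At a site $x$ that makes $b$ dominant,
\[
|k_{v^*}(x)|>m_u(x)-m_{v^*}(x)\ge\sum_{\tilde v\in\mathcal F,\ \tilde v\ne v}|k_{\tilde v^*}(x)| .
\]
The $k_{v^*}$ are thus independent by strict diagonal dominance. The $k_v$ are obtained from them by a unitriangular transformation, which proves the claim.

The same holds with ``second'' in place of ``first''. The short chains are therefore covered by $26$ independent families. By (\ref{D}) in the pruned diagram they contribute at most $26BG_u$.\done

We now turn Lemma 2 into weights that absorb the small divisors. Take $A$ large in terms of $d,\beta,B$, and set
\begin{gather*}
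j_0=\lceil A\log(1/\sigma)\rceil,\qquad K_j=A^2j_0(5/4)^{j-j_0},\qquad L_j=AK_j,\\
s_j=\tfrac14\sigma(3/4)^{j-j_0},\qquad\sigma_{j_0}=2\sigma,\qquad\sigma_{j+1}=\sigma_j-s_j .
\end{gather*}
For $j\ge j_0$ we then have
\begin{equation}
\sigma_j>\sigma,\qquad L_j\ge A^3j,\qquad2^js_j\ge16L_j .
\label{scales}
\end{equation}
Let $\mathcal G$ be the closed set of real nonresonant $\Omega$ with $\operatorname{dist}(\Omega_p,\mathcal I_p)\le\tau_p/2$. For $\Omega\in\mathcal G$ and $\supp k\subset S\subset\Lambda$, define
\[
w_j(k,S)=\inf\Big\{AG-\sum_{l<j}\ \sum_{v\in\mathcal P_l\text{ marked}}\big(\lambda(k_v)+A^2l\big)\Big\}.
\]
The infimum is over diagrams of depth $j$ with atoms in $S$ and total vector $k$, the empty one included. By (\ref{gcost}) there are at most $G/K_l$ marked nodes of level $l$, so the terms $A^2l$ sum to at most $6G$. Lemma 2 and the trivial diagram give
\begin{equation}
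\tfrac12Ag_j(k)\le w_j(k,S)\le Ag_j(k).
\label{w1}
\end{equation}
Merging the roots of two diagrams gives
\begin{equation}
w_j(k+k',S\cup S')\le w_j(k,S)+w_j(k',S').
\label{w2}
\end{equation}
Adding one level above the root gives
\begin{equation}
w_{j+1}(k,S)\le w_j(k,S)+AN_{j+1}(S)-\big[\lambda(k)+A^2j\big],
\label{w3}
\end{equation}
where the bracket is present when $\diam S<2^j$ and $K_j\le g_j(k)\le8K_j$, and is omitted otherwise. A connected set $S$ is covered by a walk of $2|S|$ steps, so that $N_{j+1}(S)\le c(1+2^{-j}|S|)$.

For the iteration we expand around the torus in Cartesian variables, as in \cite{Bo}, and use the frequencies as parameters, as in \cite{Po2}. Given complex parameters $|I_p|<\rho_p$, put $J_p=z_p\bar z_p-I_p$. Let $z^k$ be the product of the $z_p^{k_p}$ with $k_p>0$ and the $\bar z_p^{|k_p|}$ with $k_p<0$. Every polynomial is uniquely a combination of the $z^kJ^\alpha$.

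A \emph{term} is an expression $f=f_0z^kJ^\alpha$ together with a connected \emph{footprint} $S\subset\Lambda$ containing the supports of $k$ and $\alpha$. Its length and modulus are
\[
T=|S|+|k|+2|\alpha|,\qquad|f|=|f_0|\prod_p(2\sqrt{\rho_p})^{|k_p|}(2\rho_p)^{\alpha_p}.
\]
The modulus bounds $f$ on $|z_p|,|\bar z_p|\le\sqrt{\rho_p}$. The total modulus is submultiplicative, because that of $I_p+J_p$ is at most $3\rho_p$. Differentiation in $z_x$ or $\bar z_x$ multiplies it by at most $n_x/(2\sqrt{\rho_x})$, where $n_x=|k_x|+2\alpha_x$.

The Poisson bracket of two terms $f,f'$ vanishes unless their footprints meet, and we give it the footprint $S\cup S'$. Its terms have vector $k+k'$, length at most $T+T'$, and degree at least $|\alpha|+|\alpha'|-1$ in $J$. Their total modulus is at most $|f||f'|\sum_xn_xn'_x/\rho_x$.

Let $\rho_S,\tau_S$ denote maxima over $S$. For a series of terms put
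\[
\|P\|_{\sigma',j,L}=\max_y\sum_{f:\,y\in S}\frac{|f|}{\rho_S\tau_S}\,e^{\sigma'T+\max\{w_j(k,S),\,L\}},
\]
and let $\|\cdot\|'$ be the same norm without $\tau_S$. Write $\ad_FP=\{P,F\}$. If all terms of $F$ have length less than $2^j$, then
\begin{equation}
\frac1{n!}\|\ad_F^nP\|_{\sigma'-\delta,\,j+1,\,L+nL'}
\le\Big(\frac{2^{(\beta+1)j+1}}{\delta}\|F\|'_{\sigma',j+1,L'}\Big)^n\|P\|_{\sigma',j+1,L}.
\label{lie}
\end{equation}
To see this, consider one bracket and use (\ref{w2}), $\rho_{S'}/\rho_x\le2^{\beta j}$ and $Te^{-\delta T}\le1/(e\delta)$. If $y\in S$, sum first over the $f'$ with $x\in S'$, using $n'_x\le2^j$ and $\sum_xn_x\le T$. If $y\in S'$, sum first over the $f$ with $x\in S$, using $n_x\le T$ and $\sum_xn'_x\le2^j$. This gives the constant $2^{(\beta+1)j+1}/(e\delta)$. Applying it $n$ times with $\delta/n$, and using $n^n\le e^nn!$, gives (\ref{lie}).

\pf{Proof of the Proposition} Write $\|\varpi\|_\tau=\max_p|\varpi_p|/\tau_p$. Let $\mathcal O_j$ be the complex neighbourhood of $\mathcal G$ of radius $h_j=e^{-L_j/2}$ in this norm. Dropping constants, we construct Hamiltonians
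\[
H_j=\varpi\cdot J+P^0+P^1+P^2 ,
\]
where $P^0,P^1,P^2$ have degree $0$, $1$ and at least $2$ in $J$. They are analytic in $I$ and $\varpi\in\mathcal O_j$, and real for real parameters. Whenever $\Omega\in\mathcal G$ and $\|\varpi-\Omega\|_\tau<h_j$, they satisfy, with the weights of $\Omega$,
\begin{equation}
\|P^0\|_{\sigma_j,j,3L_j}+\|P^1\|_{\sigma_j,j,2L_j}+\|P^2\|_{\sigma_j,j,0}\le M_j:=e^{A^{3/2}j}.
\label{ind}
\end{equation}

Start from $H_{j_0}=H$ with $\varpi=\omega$. Give each monomial and its conjugate a common footprint by joining one of its sites to the others along shortest paths. Then $T\le5+3\diam\nu$ and $w_{j_0}\le4A(j_0+2)\le3L_{j_0}$. By (\ref{small}), the left side of (\ref{ind}) is at most $c\,\sigma^{a-4d-1}e^{3L_{j_0}}$. Since $L_{j_0}\le2A^4\log(1/\sigma)$, this is at most $1$ for a large $a$ independent of $\sigma$.

Assume (\ref{ind}) at step $j$, and write $L=L_j$. By (\ref{w3}) and (\ref{scales}), the same bound holds with weight $w_{j+1}$, with exponent $\sigma_j-s_j/4$, and with right side $e^{cA}M_j$. Split
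\[
P^0+P^1=R'+\kappa\cdot J+R''.
\]
Here $R''$ contains the terms with $T\ge2^j$ or $g_j(k)>8K_j$. Of the other terms, $R'$ contains those with $k\ne0$, and $\kappa\cdot J$ those with $k=0$. The splitting does not depend on $\Omega$.

In $R''$, either $s_jT/4\ge4L$, or $w_j\ge4L$ by (\ref{w1}). This and (\ref{ind}) give
\begin{equation}
\|R''\|_{\sigma_{j+1},j+1,4L}\le e^{cA}M_j,\qquad
\|\kappa\|_\tau\le2^{2\beta j}M_je^{-2L}\le e^{-7L/4}.
\label{rest}
\end{equation}

In $R'$, (\ref{D1}) gives $\lambda(k)\le8BK_j\le L/100$. Since $|k\cdot(\varpi-\Omega)|\le2^j\tau_Sh_j$, it follows that
\[
|k\cdot\varpi|\ge2^{-\beta j-1}\tau_S\,e^{-\lambda(k)}.
\]
Moreover $\lambda(k)+A^2j\le L/8$, and for $m=2,3$,
\begin{equation}
\max\{w_{j+1},(m-\tfrac18)L\}+\lambda(k)+A^2j\le\max\{w_j,mL\}+cA .
\label{absorb}
\end{equation}
If $g_j(k)\ge K_j$, this follows from (\ref{w3}) with the bracket. Otherwise it follows from (\ref{w3}) without the bracket, because $w_j\le L$ by (\ref{w1}).

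Solve $\{\varpi\cdot J,F\}=-R'$. Up to a phase, this divides each term by $k\cdot\varpi$. By (\ref{absorb}), the parts of $F$ of degree $0$ and $1$ in $J$ satisfy
\begin{equation}
\|F^0\|'_{\sigma_j,j+1,23L/8}+\|F^1\|'_{\sigma_j,j+1,15L/8}\le2^{\beta j+1}e^{cA-A^2j}M_j\le e^{-A^2j/2}.
\label{F}
\end{equation}
With $\delta=s_j/2\ge2^{-j}$, the ratio in (\ref{lie}) is at most $1/2$. The time-one flow of $F$ transforms $H_j$ into
\[
(\varpi+\kappa)\cdot J+R''+P^2+\sum_{n\ge1}\frac1{n!}\ad_F^n\Big(P^0+P^1+P^2-\frac{R'}{n+1}\Big).
\]
Its terms fall into three groups.
\begin{itemize}
\item $P^2$ and $\{P^2,F^1\}$ have degree at least $2$ in $J$, so no gain is needed.
\item $\{P^2,F^0\}$ has degree at least $1$. The last index of its norm is $23L/8\ge2L_{j+1}$.
\item All remaining terms have last index at least $15L/4=3L_{j+1}$, by (\ref{lie}), (\ref{rest}) and (\ref{F}).
\end{itemize}
This gives (\ref{ind}) at step $j+1$, with right side $c\,e^{cA}M_j\le M_{j+1}$.

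Finally take $\varpi_+=\varpi+\kappa(\varpi,I)$ as the new parameter. By (\ref{rest}), Cauchy's estimate and the contraction principle, each $\varpi_+\in\mathcal O_{j+1}$ has a unique preimage within distance $e^{-7L/4}$. It is analytic, and real for real data. If $\varpi_+$ is within $h_{j+1}$ of $\Omega\in\mathcal G$, then $\varpi$ is within $h_j/2$ of the same $\Omega$. This completes the step.

Let $\omega^{(j)}(\varpi,I)$ and $Z^{(j)}_p(z,\bar z;\varpi,I)$ be the original frequencies and coordinates, expressed at step $j$. All footprints in $Z_p^{(j)}$ contain $p$, and we measure it by $\rho_p^{-1/2}\sum|f|e^{\sigma_jT}$. The proof of (\ref{lie}) without weights, together with (\ref{F}), shows that the flow of $F$ changes it by a relative amount at most $e^{-15L_j/8}$. The change of parameter costs $ce^{-7L_j/4}/h_j$ by Cauchy's estimate.

Inductively, $\omega^{(j)}-\varpi$ and $Z_p^{(j)}-z_p$ stay bounded by $1$, and their increments on $\mathcal O_{j+1}$ are at most $ce^{-5L_j/4}$. On $\mathcal G$ the increments have Lipschitz constant at most $ce^{-5L_j/4}/h_{j+1}=ce^{-5L_j/8}$. Here we use Cauchy's estimate for points closer than $h_{j+1}/2$, and the uniform bound for the others.

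Thus the limits $\omega^\infty,Z^\infty$ exist. Set $I_p=|\zeta_p|^2$ with $|\zeta_p|\le\sqrt{\rho_p}/2$, and write
\[
\omega^\infty=\Omega+f_1(\Omega,\zeta),\qquad Z^\infty(\zeta)=\zeta+f_2(\Omega,\zeta).
\]
In the maximum norms with weights $\tau_p$ and $\sqrt{\rho_p}$, the maps $f_1,f_2$ and their Lipschitz constants are at most $\eta=e^{-L_{j_0}/2}$. For the dependence on $\zeta$ we have used Cauchy's estimate in $z,\bar z$ and $I$.

The displacements are small enough that all the flows can be composed on $|z_p|<3\sqrt{\rho_p}/4$. On $J=0$ the vector field of $P^2$ vanishes, and that of $P^0+P^1$ tends to zero. Passing to the limit in the conjugacy shows that $t\mapsto Z^\infty((\zeta_pe^{-i\Omega_pt})_p)$ solves the original equations with $\omega=\omega^\infty$.

It remains to match the given frequencies and initial condition. Extend each real component of $f_1,f_2$ to all $(\Omega,\zeta)$, keeping its bound and Lipschitz constant. For every $\omega\in\prod_p\mathcal I_p$ the equations
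\[
\Omega+f_1(\Omega,\zeta)=\omega,\qquad\zeta+f_2(\Omega,\zeta)=z^0(\omega)
\]
have a unique solution, which lies within $2\eta$ of $(\omega,z^0)$. By Cauchy's estimate $z^0$ is $1$-Lipschitz, so $\omega\mapsto\Omega-\omega$ has Lipschitz constant at most $c\eta\le1/2$.

Fix the $\omega_p$ outside a set $U$. The map $(\omega_p)_{p\in U}\mapsto(\Omega_p)_{p\in U}$ is injective, with a $2$-Lipschitz inverse. It therefore increases densities by at most $2^{|U|}$, and Lemma 1 applies. Hence $\Omega\in\mathcal G$ with probability at least $1-\sum_p\tau_p/W_p$. On this event the solution constructed above is the required one. The bound on $Z_p^\infty-z_p$, with $T\ge|k|+r_p(k)$ and $c\eta\le\sigma$, gives (\ref{concl}).\done

\pf{Proof of Theorem 2} We may assume $\mu(0)\ne0$. Restrict (\ref{modes}) and $\mu(0)$ to a box $\Lambda$, and apply the Proposition with
\[
\beta=d+1,\quad\Gamma=P_0W,\quad\sigma=1/(8\xi),\quad\rho_p=16b_p^2,\quad\tau_p=\sigma^{-a}|\chi|\rho_p .
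\]
Then (\ref{small}) holds. The exceptional probability is at most $\sum_p\tau_p/W\le c\,\xi^aP_0|\chi|\mathcal N$, uniformly in $\Lambda$.

Let the boxes increase to $\mathbb Z^d$. By Fatou's lemma, outside an event obeying the same bound, (\ref{concl}) holds for infinitely many boxes. Along a subsequence all the $\Omega_p$ and $c_{p,k}$ converge. The exponential weight makes the convergence hold in $\ell^1$ with respect to $k$, and both inequalities in (\ref{concl}) pass to the limit. Since $\sum_p\rho_p<\infty$, the solutions converge in $\ell^2$, locally uniformly in time. The vector field is locally Lipschitz on $\ell^2$, so the limit is the unique solution with the given initial condition.\done

We now return to eq.~(\ref{dnls}), whose eigenvalues are not independent and whose eigenvectors are not uniformly localized. By scaling, take $W=1$ and $|\chi|=1$, so that $C$ is small. For a nonzero initial condition define
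\[
X_n=\inf_m\big(|\psi_m(0)|^{-1/35}+|n-m|\big),\qquad\theta=\sum_nX_n^{-2}.
\]
We may assume that $\sum_m|\psi_m(0)|^{1/35}$ is as small as we like, since otherwise the probability bound in Theorem 1 is empty for large $c$. Then
\[
\theta\le3\sum_m|\psi_m(0)|^{1/35},\qquad|\psi_n(0)|\le X_n^{-35},\qquad|X_n-X_m|\le|n-m| ,
\]
and all the $X_n$ are large. From here on, $c$ and the constants in $\lesssim$ are absolute.

We say that a matrix is $O(X^r)$ if, for each $\gamma<1$, its $(p,q)$ entries are at most $c_\gamma X_p^re^{-\gamma|p-q|}$. Since $X_q\le X_p(1+|p-q|)$, orders add under multiplication. An entire function of an $O(1)$ matrix is $O(1)$, because exponentially weighted row sums define algebra norms.

Let $\mathsf H_\Delta$ be the linear operator in (\ref{dnls}) restricted to a finite interval $\Delta$. Let $\mathcal Q_\Delta(n,m)=\sum_\phi|\phi_n\phi_m|$, the sum being over its real normalized eigenvectors. We use two known estimates, both uniform in $\Delta$ and in small $C$:
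\begin{equation}
\mathbb E\,\mathcal Q_\Delta(n,m)\le c\,e^{-2|n-m|},\qquad
\mathbb P\{\mathsf H_\Delta\text{ has a level spacing}<\delta\}\le c|\Delta|^2\delta .
\label{known}
\end{equation}
The first is the eigenfunction correlator bound at strong disorder \cite{Ai,AW}. The second follows, by covering the spectrum, from Minami's bound $c|\Delta|^2\delta^2$ for the probability of two eigenvalues in a given interval of length $\delta$ \cite{Mi}.

\stmt{Lemma 3}\emph{Let $\Lambda$ be a finite interval. With probability at least $1-c\theta$, the eigenpairs $(E_p,\phi^{(p)})$ of $\mathsf H=\mathsf H_\Lambda$ can be labelled by $p\in\Lambda$ so that:}
\begin{itemize}
\item[(a)] $|\phi^{(p)}_n|\le X_p^2e^{-|n-p|}$;
\item[(b)] $|E_p-E_q|\gtrsim(X_p+|p-q|)^{-5}$ \emph{for} $p\ne q$;
\item[(c)] \emph{the matrix $\Phi_{pn}=(\phi^{(p)}_n)^2=\partial E_p/\partial\epsilon_n$ is invertible, and $|x_p|\le X_p^{-48}$ for all $p$ implies $|(\Phi^{-1}x)_n|\lesssim X_n^{-37}$ for all $n$.}
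\end{itemize}

\pf{Proof} For (a), put $f(\phi,m)=X_m^{-2}\sum_ne^{|n-m|}|\phi_n|$. By (\ref{known}), the sum $\sum_{\phi,m}\phi_m^2f(\phi,m)$ has expectation $\lesssim\theta$, so it is at most $1$ with the required probability. The matrix $(\phi_m^2)$ is doubly stochastic, and hence an average of permutation matrices. One of these permutations gives a labelling with $\sum_pf(\phi^{(p)},p)\le1$.

For (b), write $\Delta_\ell(y)=[y-\ell,y+\ell]\cap\Lambda$. By (\ref{known}), outside probability $c\theta$, all level spacings on $\Delta_\ell(y)$ are at least $\ell^{-5}$, for all $y$ and all integers $\ell\ge X_y$. Take $y=p$ and $\ell=\lceil X_p\rceil+2|p-q|$. By (a), the restrictions of $\phi^{(p)},\phi^{(q)}$ are orthonormal eigenvectors on this interval up to errors exponentially small in $\ell$. Hence $|E_p-E_q|\ge\ell^{-5}/2$.

The proof of (c) has three steps.

(i) \emph{A Wegner estimate.} For an antisymmetric matrix $Y$ on $\Delta$, let $\mathcal L_\Delta Y$ consist of the entries of $[\mathsf H_\Delta,Y]$ above the diagonal:
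\[
(\mathcal L_\Delta Y)_{nm}=(\epsilon_n-\epsilon_m)Y_{nm}-C(Y_{n+1,m}+Y_{n-1,m}-Y_{n,m+1}-Y_{n,m-1}),\qquad n<m.
\]
Because $Y_{nn}=0$, this is a self-adjoint operator on the pairs $n<m$ in $\Delta$.

Fix $n_0\in\Delta$ and tilt the potential, $\epsilon_n\mapsto\epsilon_n-t(n-n_0)$. This adds $t(m-n)$ to $\mathcal L_\Delta$, so each eigenvalue increases with speed at least $1$. As in Wegner's argument \cite{We}, the values of $t$ for which some eigenvalue lies in $[-\delta,\delta]$ have total length at most $|\Delta|^2\delta$. Parametrize the cube of potentials by these lines and their entry points. The Jacobian on the face belonging to $n$ is $|n-n_0|$, and therefore
\begin{equation}
\mathbb P\{\|\mathcal L_\Delta^{-1}\|>1/\delta\}\le|\Delta|^4\delta .
\label{wegner}
\end{equation}

(ii) \emph{Decay.} We use a multiscale argument in the manner of \cite{FS}. Call an antisymmetric $Y$ on $\Lambda$ \emph{harmonic on} $\Delta$ if $[\mathsf H,Y]_{nm}=0$ for all $n\ne m$ in $\Delta$. Let $|Y|_\Delta$ be the largest modulus of an entry with both indices in $\Delta$; entries outside $\Lambda$ and empty maxima are zero. Call $(y,\ell)$ \emph{good} if
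\[
|Y|_{\Delta_\ell(y)}\le e^{-\ell^{1/4}}|Y|_{\Delta_{3\ell+1}(y)}\quad\text{for every $Y$ harmonic on }\Delta_{3\ell}(y).
\]
This event depends only on the potential in $\Delta_{3\ell}(y)$. We claim that, for all $y\in\mathbb Z$, it fails with probability at most $\ell^{-10}$ along the scales $\ell_{i+1}=\ell_i^2$, where $\ell_0$ is a large absolute constant.

At scale $\ell_0$, take $C$ small. With the required probability, $|\epsilon_n-\epsilon_m|>|C|^{1/2}$ for all $n\ne m$ in the interval. The equation then gives the factor $4|C|^{1/2}\le e^{-\ell_0^{1/4}}$.

To pass from $\ell$ to $\ell^2$, take $y=0$ and $\Delta=\Delta_{3\ell^2}(0)$. By (\ref{known}) and (\ref{wegner}), the following hold outside probability $\ell^{-20}/2$: the level spacings of $\mathsf H_\Delta$ are at least $\ell^{-c}$, we have $\mathcal Q_\Delta(n,m)\le\ell^ce^{-|n-m|}$, and $\|\mathcal L_{\Delta'}^{-1}\|\le\ell^c$ for every subinterval $\Delta'$.

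We also require sites $y_-\in[-2\ell^2,-\ell^2)$ and $y_+\in(\ell^2,2\ell^2]$ such that $(n,\ell)$ is good whenever $|n-y_\pm|\le5\ell^{3/2}$. Three well separated candidates on each side give independent trials. So this fails with probability at most $2(11\ell^{3/2-10})^3\le\ell^{-20}/2$.

Let $Y$ be harmonic on $\Delta$, with $|Y|_{\Delta_{3\ell^2+1}(0)}\le1$. The commutator $D$ of $\mathsf H_\Delta$ with the restriction of $Y$ has bounded entries. It is supported on the diagonal and on the rows and columns $\pm3\ell^2$. In the eigenbasis of $\mathsf H_\Delta$, the restriction of $Y$ has zero diagonal by antisymmetry, and its other entries are those of $D$ divided by eigenvalue differences. Thus, for $|n|,|m|\le5\ell^2/2$ and $|n-m|>\ell$,
\[
|Y_{nm}|\le\ell^c\sum_{n',m'}\mathcal Q_\Delta(n,n')\,|D_{n'm'}|\,\mathcal Q_\Delta(m',m)\le e^{-\ell/2}.
\]
Put $Y^*(n)=\max_{|m|\le5\ell^2/2}|Y_{nm}|$. At each of the good sites near $y_\pm$,
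\[
Y^*(n)\le\max\Big\{e^{-\ell/2},\ e^{-\ell^{1/4}}\max_{|n'-n|\le3\ell+1}Y^*(n')\Big\}.
\]
Iterating $\lceil\ell^{1/2}\rceil$ times gives $Y^*(y_\pm)\le e^{-\ell^{3/4}}$. On $\Delta'=(y_-,y_+)\cap\Lambda$, applying $\mathcal L_{\Delta'}$ to the restriction of $Y$ leaves only boundary terms from the rows and columns $y_\pm$. Hence $|Y|_{\Delta'}\le\ell^ce^{-\ell^{3/4}}\le e^{-\ell^{1/2}}$, which proves the claim.

(iii) \emph{Inversion.} For each $y\in\Lambda$ choose a scale with $(X_y/8)^{1/2}<\ell\le X_y/8$, and put $\Delta=\Delta_{3\ell}(y)$. Outside probability $c\theta$, for all $y$, the pair $(y,\ell)$ is good and $\|\mathcal L_\Delta^{-1}\|\le X_y^6$. On $\Delta_{3\ell+1}(y)$ all the $X_n$ are comparable to $X_y$.

Suppose $\Phi v=x$ with $|x_p|\le X_p^{-48}$, and let $M=\max_nX_n^{37}|v_n|$. Put $\hat v_{pq}=\sum_nv_n\phi_n^{(p)}\phi_n^{(q)}$. Let $Y$ be the antisymmetric matrix whose off-diagonal entries in the eigenbasis are $\hat v_{pq}/(E_p-E_q)$. Then
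\[
[\mathsf H,Y]=\operatorname{diag}(v)-\mathsf F,\qquad\mathsf F_{nm}=\sum_px_p\phi^{(p)}_n\phi^{(p)}_m .
\]
By (a) the eigenvector matrix is $O(X^2)$, and by (b) division by $E_p-E_q$ raises the order by $5$. So $\mathsf F=O(X^{-44})$ and, in the site basis, $Y=M\cdot O(X^{-24})$.

Let $Y'=-\mathcal L_\Delta^{-1}\mathsf F$, extended antisymmetrically and by zero. Its entries are $\lesssim X_y^6\cdot X_y\cdot X_y^{-44}=X_y^{-37}$, and $Y-Y'$ is harmonic on $\Delta$. Therefore
\[
|v_y|\le|\mathsf F_{yy}|+4|C|\,|Y|_{\Delta_\ell(y)}\lesssim X_y^{-37}+e^{-\ell^{1/4}}MX_y^{-24}.
\]
Since $X_y$ is large, this gives $M\le c+M/2$, which is the bound in (c). Applied to multiples of a kernel vector, the bound also shows that $\Phi$ is invertible.\done

\pf{Proof of Theorem 1} We work first on a finite interval $\Lambda$. Divide the range of each $\epsilon_n$ into $\lfloor X_n^{35}\rfloor$ equal parts. This divides the space of potentials into cells. The cells containing a potential $\epsilon^0$ for which Lemma 3 holds have total probability at least $1-c\theta$. Fix such a cell $\mathcal C$ and such an $\epsilon^0$. From now on $E_p$, the eigenvector matrix $\phi$, and $\Phi$ refer to $\epsilon^0$.

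Let the $x_p$ be independent and uniform in $[-X_p^{-48},X_p^{-48}]$. Independently, let $\epsilon'$ be uniform in the box $\mathcal C'$ obtained by enlarging each side of $\mathcal C$ by $cX_n^{-37}$ at both ends. By Lemma 3(c), the potential
\[
\epsilon=\epsilon'+\Phi^{-1}x
\]
has the constant density $1/|\mathcal C'|$ on $\mathcal C$. Also $|\mathcal C'|/|\mathcal C|\le e^{c\theta}\le2$. It therefore suffices to bound the exceptional probability for this $\epsilon$, with $\epsilon'$ held fixed.

Put $v=\epsilon-\epsilon^0$ and $\omega=E+\Phi v$. Then $\omega$ is a fixed vector plus $x$. Its components are thus independent and uniform, with $W_p=2X_p^{-48}$. We regard $v$ as an affine function of $\omega$. For complex $|x_p|\le2X_p^{-48}$ it satisfies $|v_n|\lesssim X_n^{-35}$.

With $\hat v$ as before, let $\Theta_{pq}=\hat v_{pq}/(E_q-E_p)$ for $p\ne q$, and $\Theta_{pp}=0$. Then $\hat v=O(X^{-31})$ and $\Theta=O(X^{-26})$. The matrix $\mathsf U=\phi\,e^\Theta=O(X^2)$ is analytic in $\omega$, and is real orthogonal for real $\omega$. Since $[\operatorname{diag}E,\Theta]$ cancels the off-diagonal part of $\hat v$,
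\[
\mathsf U^{T}\mathsf H(\epsilon)\,\mathsf U=e^{-\Theta}(\operatorname{diag}E+\hat v)\,e^{\Theta}=\operatorname{diag}\omega+O(X^{-52}).
\]
In the canonical variables $z=\mathsf U^T\psi$, a quartic monomial containing the site $p$ has coefficient $\lesssim X_p^8e^{-\diam\nu/2}$. The initial condition satisfies $|z_p^0|\lesssim X_p^{-33}$. Choose
\[
\rho_p=X_p^{-60},\qquad\tau_p=X_p^{-50},\qquad\beta=60,\qquad\Gamma=1,\qquad\sigma=1/16 .
\]
For both the quadratic remainder and the quartic part,
\[
|P_\nu|\,(\sqrt\rho)^\nu\lesssim X_p^{-2}\,e^{-\diam\nu/2}\rho_p\tau_p ,
\]
where $p$ is the site of $\nu$ with the smallest $X_p$. Since all the $X_p$ are large, (\ref{small}) holds. The Proposition applies, with exceptional probability at most $\sum_p\tau_p/W_p\le\theta/2$.

Return to $\psi=\mathsf Uz$ and sum over the cells. With probability at least $1-c\theta$, uniformly in $\Lambda$, the solution has the form (\ref{ap}) with
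\[
\sum_k|c_{n,k}|\,e^{\sigma(|k|+r_n(k))}\lesssim X_n^{-28}.
\]
Its frequencies are bounded and obey the lower bound in (\ref{concl}). The limit $\Lambda\to\mathbb Z$ is now taken as in the proof of Theorem 2. Finally, if $\psi_n(0)=O(|n|^{-\gamma})$ with $\gamma>35$, then $X_n$ grows at least linearly in $|n|$, which gives the last assertion.\done

In summary, the resonance estimate of \cite{JKA} holds to all orders when the mode frequencies are independent and the couplings decay exponentially. Square summability is then the only condition on the wave packet, and the exceptional probability is at most linear in its squared norm. For the random DNLS chain itself, prescribed packets with power-law tails are almost periodic with a probability that tends to one with their amplitude.

Two parts of the picture proposed in \cite{JKA} are not established here. For eq.~(\ref{dnls}) we need strong disorder and the exponent $1/70$, which we have not optimized, so general $\ell^2$ data and weak disorder are not covered for that equation. In Theorem 2 we obtain some power of $\xi$, rather than the power $2$ suggested by the lowest order resonances.

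\end{document}
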